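# The minimax risk of a network experiment, up to the sharp factor π/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known general bounds on the minimax risk of a network experiment with $n$ units can differ by a factor of order $\sqrt n$. We show that one concave program gives this risk within a factor $\pi/2$, for every network, every linear estimand and every moment order $q\in[2,\infty]$. Linear estimators are therefore always within $\pi/2$ of optimal, and we show that this constant is best possible. This also proves a conjecture of Chen, Valiant and Valiant. Finally, we prove that the minimax risk is NP-hard to approximate within $n^{1/2-\varepsilon}$, while a factor $O(\sqrt n)$ is achievable in polynomial time.

## 1. The problem

### Network experiments

Let $G$ be a graph on $n$ units and let $z\in\{0,1\}^n$ be a treatment assignment. The outcome of unit $i$ is an arbitrary function of the treatments in its closed neighbourhood $N[i]$.

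A *contrastive effect* specifies two distinct treatment configurations on each $N[i]$, with outcomes $y_{i,1}$ and $y_{i,0}$. The estimand is
$$\tau=\frac1n\sum_i (y_{i,1}-y_{i,0}).$$
For the *direct effect*, $y_{i,e}$ is observed when $z_i=e$ and no neighbour of $i$ is treated. For the *global effect*, it is observed when all of $N[i]$ receives $e$.

The outcome class $K_q$ is defined by $\frac1n\sum_i|y_{i,e}|^q\le1$ for $e=0,1$, or by $|y_{i,e}|\le 1$ when $q=\infty$. Outcomes under other configurations play no role: our lower bounds set them to zero and our estimators ignore them.

The *conflict graph* $H$ has vertex set $[n]\times\{0,1\}$, with two vertices adjacent when their configurations disagree at some unit. A set of outcomes can be observed together exactly when it is independent in $H$.

### A general model

Let $V$ and $\Omega$ be finite sets and let $y\in\mathbb R^V$ be unknown. An intervention $z\in\Omega$ reveals the coordinates of $y$ in a set $S_z\subseteq V$. The target is $\langle a_z,y\rangle$, where in causal problems $a_z$ does not depend on $z$. We assume that $y$ lies in
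$$K=\{y:(y_v^2)_{v\in V}\in T\},\qquad T\subseteq[0,\infty)^V\text{ nonempty, compact and convex}.$$
This covers $K_q$ for $q\geq2$, other normalisations of the moments, arbitrary finite exposure mappings, and treatment budgets.

A *design* is a distribution $p$ on $\Omega$. An *estimator* is a measurable function $f(z,y_{S_z})$. It is *linear* if it equals $\langle w_z,y\rangle$ with $\operatorname{supp}w_z\subseteq S_z$. Define
$$R(p)=\inf_f\sup_{y\in K}\mathbb E_{z\sim p}\big(f(z,y_{S_z})-\langle a_z,y\rangle\big)^2,\qquad R=\inf_pR(p).$$
Define $R_{\rm lin}(p)$ and $R_{\rm lin}$ in the same way over linear estimators. We may let estimators use auxiliary randomness, since averaging it out given $z$ preserves linearity and does not increase risk.

## 2. Previous work and new results

Kandiros, Pipis, Daskalakis and Harshaw [9] proved a spectral upper bound on $R$ using their Conflict Graph Design. Kandiros, Harshaw and Sävje [8] asked what determines $R$. For $q=2$ they proved
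$$\max\Big\{\frac1{\alpha(H)},\frac{\sqrt{d^*(H)}}n\Big\}\lesssim R\lesssim\frac{\min_U\{\lambda(H-U)+|U|\}}n .$$
Here $\alpha$ is the independence number, $\lambda$ is the largest adjacency eigenvalue, and $d^*$ is the largest $k$ such that at least $\sqrt k$ vertices have degree at least $k$. They also give bounds for $q>2$. The two sides above can differ by order $\sqrt n$, and they conjecture that sharper analyses are computationally hard.

Karwa and Airoldi [10] treat general exposure mappings and restricted designs for $q=\infty$. Their bounds match in several structured settings.

For a fixed design and bounded outcomes, Chen, Valiant and Valiant [3] approximate $R_{\rm lin}(p)$ within $\pi/2$ by a semidefinite program; see also Brown-Cohen [2]. They leave the size of $R_{\rm lin}(p)/R(p)$ open and conjecture that it is bounded by a small constant. The largest ratio they found was $1.004$.

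To state our results, put
$$\mathcal C=\{\Sigma\succeq0:\operatorname{diag}\Sigma\in T\},\qquad \Phi_z(\Sigma)=\min_{\operatorname{supp}w\subseteq S_z}(w-a_z)^\top\Sigma(w-a_z).$$
Thus $\Phi_z(\Sigma)$ is the conditional variance of $\langle a_z,g\rangle$ given $g_{S_z}$ when $g\sim N(0,\Sigma)$. As an infimum of linear functions, it is concave and upper semicontinuous. Let
$$\rho(p)=\max_{\Sigma\in\mathcal C}\sum_zp_z\Phi_z(\Sigma),\qquad \rho=\max_{\Sigma\in\mathcal C}\min_{z\in\Omega}\Phi_z(\Sigma).$$

**Theorem 1 (characterisation).** In the general model, for every design $p$,
$$\tfrac2\pi\rho(p)\le R(p)\le R_{\rm lin}(p)\le\rho(p).$$
Moreover,
$$\tfrac2\pi\rho\le R\le R_{\rm lin}\le\rho .$$

For bounded outcomes, $\rho(p)$ is the program of [3]. The essential new point is that it bounds the risk of *every* estimator from below.

**Theorem 2 (sharpness).** Let $\varepsilon>0$, and let outcomes lie in $[-1,1]$.

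1. There is a sampling design $p$ for estimating a population mean with $R_{\rm lin}(p)/R(p)\ge\pi/2-\varepsilon$.
2. There is a network on which the direct effect has $R_{\rm lin}/R\ge\pi/2-\varepsilon$.

So the conjecture of [3] holds, and the supremum of the ratio is exactly $\pi/2$. The constant $2/\pi$ in Theorem 1 cannot be increased, even for network experiments with an optimised design.

**Theorem 3 (hardness).** Fix $q\in[2,\infty]$ and $0<\varepsilon<1/4$. For the direct effect on a given $n$-unit network, it is NP-hard to distinguish $R\le n^{-1/2+\varepsilon}$ from $R\ge n^{-\varepsilon}$.

This is hardness of the kind conjectured in [8], under a deterministic reduction. The next theorem shows that the exponent is optimal for every $q$. A graph is *$d$-degenerate* if each nonempty subgraph has a vertex of degree at most $d$.

**Theorem 4 (matching algorithm).** Fix $q\in[2,\infty]$. Given a network and a contrastive effect with $d$-degenerate conflict graph, one can in polynomial time approximate $R$ within a factor $O(\sqrt d)$ and construct a design and estimator with worst-case risk $O(\sqrt d)\,R$.

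One can always take $d<2n$. For the direct effect on trees or planar networks, $d$ is bounded, so the procedure is rate-optimal.

### The approach

Gao, Harshaw, Sävje and Wang [6] proved that specification testing of exposure models is impossible. They draw the potential outcomes from a mixture of $\pm1$ tables and bound the Bayes error one intervention at a time, so that the bound holds for every design. Any two of their signs are independent, equal or opposite.

Our lower bound for estimation has a similar form, using the signs of an *arbitrary* Gaussian vector. These mixtures turn out to be always least favourable within a factor $\pi/2$.

Gaussian sign rounding is the device behind Nesterov's $\pi/2$ theorem [12]. Aronow and Lopatto [1] use a projection argument for independent signs. The convexity condition on $T$ comes from Donoho, Liu and MacGibbon [4].

## 3. Proof of Theorem 1

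We use Sion's minimax theorem [13] in the following form. Let $F(x,w)$ be concave and upper semicontinuous in $x$ on a compact convex set, and convex and continuous in $w$ on a convex set. Then $\inf_w\max_xF=\max_x\inf_wF$.

**Upper bound.** For a linear estimator $w=(w_z)$, put
$$M(p,w)=\sum_zp_z(w_z-a_z)(w_z-a_z)^\top .$$
Its risk at $y\in K$ is $\operatorname{tr}(M(p,w)\,yy^\top)$, and $yy^\top\in\mathcal C$. The set $\mathcal C$ is compact and convex, so
$$R_{\rm lin}(p)\le\inf_w\max_{\Sigma\in\mathcal C}\operatorname{tr}(M(p,w)\Sigma)=\max_{\Sigma\in\mathcal C}\inf_w\operatorname{tr}(M(p,w)\Sigma)=\rho(p).\tag{1}$$

**Lower bound.** Fix $\Sigma\in\mathcal C$. Draw $g\sim N(0,\Sigma)$ and set
$$y_v=\sqrt{\Sigma_{vv}}\,\operatorname{sgn}(g_v).$$
Almost surely $y_v^2=\Sigma_{vv}$ for all $v$, so $y\in K$.

For $S\subseteq V$, let $\mathcal H_S$ be the linear span of $\{g_v:v\in S\}$ in $L^2$. Let $\Pi$ be the orthogonal projection onto $\mathcal H_V$.

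*Claim. If $X\in L^2$ is a function of $g_S$, then $\Pi X\in\mathcal H_S$.*

Indeed, let $h\in\mathcal H_V$ be orthogonal to $\mathcal H_S$. The pair $(h,g_S)$ is centred and jointly Gaussian, so $h$ is independent of $g_S$. Hence $\mathbb E[h\,\Pi X]=\mathbb E[hX]=0$. This proves the claim.

With $S=\{v\}$, the claim shows that $\Pi y_v$ is a multiple of $g_v$. Since $\mathbb E[y_vg_v]=\sqrt{2/\pi}\,\Sigma_{vv}$, we get
$$\Pi y_v=\sqrt{2/\pi}\;g_v.$$

Now take an estimator $f$ with finite worst-case risk, and fix $z$ with $p_z>0$. The variable $f(z,y_{S_z})$ is square integrable and is a function of $g_{S_z}$. By the claim, its projection is $\sqrt{2/\pi}\,\langle w_z,g\rangle$ for some $w_z$ supported on $S_z$. Projections do not increase norms, so
$$\mathbb E\big(f(z,y_{S_z})-\langle a_z,y\rangle\big)^2\ \ge\ \tfrac2\pi\,\mathbb E\langle w_z-a_z,g\rangle^2\ \ge\ \tfrac2\pi\Phi_z(\Sigma).$$
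Average over $z\sim p$. Worst-case risk is at least Bayes risk, so maximising over $\Sigma$ gives $R(p)\ge\frac2\pi\rho(p)$.

**Optimising the design.** Sion's theorem applied to $\sum_zp_z\Phi_z(\Sigma)$ gives $\inf_p\rho(p)=\rho$. Taking infima over $p$ completes the proof. ∎

**Example.** Consider the global effect on a $d$-regular network. With independent standard normals $\xi_{j,e}$, set
$$g_{i,e}=(d+1)^{-1/2}\sum_{j\in N[i]}\xi_{j,e}.$$
Under any $z$, no observed coordinate involves any of the $n$ variables $\xi_{j,1-z_j}$. Each of them has coefficient $\pm\sqrt{d+1}/n$ in the target. Hence $R\ge\frac2\pi\cdot\frac{d+1}n$ for every such network and every $q\ge2$.

## 4. A sampling lemma

Theorems 2 and 3 both use the following lemma. A bar denotes an average over a function's domain.

**Lemma 5.** Let $\mathbb F$ be a finite field of characteristic 2, let $\emptyset\ne L\subseteq\mathbb F$, and let $\lambda:\mathbb F\to A$ be an additive surjection onto a group $A$. Let $y_0,y_1$ be real functions on $L\times\mathbb F\times A$ with $\overline{y_0^2},\overline{y_1^2}\le1$. Choose $t,\beta\in\mathbb F$ and $\gamma\in A$ uniformly and independently, and put
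$$I=\{(u,\ \beta+ut,\ \gamma+\lambda(ut^2)):u\in L\}.$$
With independent fair bits $z_i$, let
$$Y=\frac2{|L|}\sum_{i\in I}(2z_i-1)\,y_{z_i}(i).$$
Then $\mathbb E\big(Y-\overline{y_1-y_0}\big)^2\le8/|L|$. Consequently, conditional on any event of probability $\delta$, the mean squared error is at most $8/(\delta|L|)$.

*Proof.* Put $\varphi=y_1-y_0$. We have
$$2(2z-1)y_z=\varphi+(2z-1)(y_1+y_0).$$
The second term is centred given $I$. It contributes $\overline{(y_1+y_0)^2}/|L|$ to the mean squared error.

For the first term, expand each $\varphi(u,\cdot,\cdot)$ in the characters of $\mathbb F\times A$. Write $\mathrm e(x)=(-1)^{\operatorname{Tr}x}$. Each character has the form $(v,\lambda(v'))\mapsto \mathrm e(\chi v+\psi v')$, and it is trivial exactly when $\chi=\psi=0$. Averaging over $\beta$ and $\gamma$ gives
$$\mathbb E\Big(\frac1{|L|}\sum_{i\in I}\varphi(i)-\bar\varphi\Big)^2=\frac1{|L|^2}\sum_{(\chi,\psi)\ne0}\mathbb E_t\Big(\sum_{u\in L}\hat\varphi_u(\chi,\psi)\,\mathrm e\big(u(\chi t+\psi t^2)\big)\Big)^2 .$$
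The map $t\mapsto\chi t+\psi t^2$ is at most two-to-one. So replacing its value by a uniform element of $\mathbb F$ costs at most a factor 2, and the inner expectation is at most $2\sum_u\hat\varphi_u(\chi,\psi)^2$. By Parseval, the right side is at most $2\overline{\varphi^2}/|L|$.

The two contributions sum to at most $4(\overline{y_0^2}+\overline{y_1^2})/|L|\le 8/|L|$. ∎

## 5. Proof of Theorem 2

In this section $o(1)$ refers to $k\to\infty$. Let $X=\{\pm1\}^k$, $m=\lceil k^{1/4}\rceil$ and $\Omega_0=[k]\times X^m$. For $\omega=(j,x^1,\dots,x^m)\in\Omega_0$, put
$$S_\omega=\{x:x_j=1\}\cup\{x^1,\dots,x^m\}.$$
The design draws $\omega$ uniformly. We observe an unknown $f:X\to[-1,1]$ on $S_\omega$ and estimate $\bar f$.

### Step 1: a nonlinear estimator with risk at most $(2/\pi+o(1))/k$

The mean of $f$ on $\{x_j=1\}$ is $h=\bar f+c_j$, where $c_j=\mathbb E_x[f(x)x_j]$. Let $\tilde\mu$ be the mean of $f(x^1),\dots,f(x^m)$, and let $\zeta=k^{-1/16}$. The estimator $\hat\mu$ is the point of $[\tilde\mu-\zeta,\tilde\mu+\zeta]$ nearest to $h$.

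Always $|\hat\mu-\bar f|\le2$. By Hoeffding's inequality, the interval contains $\bar f$ except with probability at most $2e^{-m\zeta^2/2}=o(1/k)$. When it does, $|\hat\mu-\bar f|\le\min(|c_j|,2\zeta)$. The risk is therefore at most $(\sigma^2+o(1))/k$, where
$$\alpha_j=\operatorname{sgn}(c_j)\min(|c_j|,2\zeta),\qquad\sigma^2=\sum_j\alpha_j^2 .$$

We bound $\sigma^2$ as in the "$2/\pi$ theorem" of Khot, Kindler, Mossel and O'Donnell [11]. The $L^1$ Berry–Esseen theorem [7] states that a sum of independent centred variables $\xi_j$ with total variance $\sigma^2>0$ is within Wasserstein-1 distance $\sigma^{-2}\sum_j\mathbb E|\xi_j|^3$ of $N(0,\sigma^2)$. Thus
$$\sigma^2\le\sum_j\alpha_jc_j=\mathbb E_x[f(x)\langle\alpha,x\rangle]\le\mathbb E_x|\langle\alpha,x\rangle|\le\sigma\sqrt{2/\pi}+2\zeta\le\frac{\sigma^2}2+\frac1\pi+2\zeta .$$
So $\sigma^2\le2/\pi+4\zeta$, uniformly in $f$.

### Step 2: linear estimators have risk at least $(1-o(1))/k$

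Let $\eta=k^{-1/8}$. Take $J$ uniform in $[k]$ and fair signs $\theta$ and $(\xi_x)_{x\in X}$, all independent. Use the prior
$$f(x)=(1-2\eta)x_J+\eta\theta+\eta\xi_x,\tag{2}$$
which takes values in $[-1,1]$ for large $k$. For $w\in\mathbb R^X$, write
$$\hat w_l=\sum_xw_xx_l,\qquad N(w)=\Big(\sum_xw_x-1\Big)^2+\sum_x(w_x-2^{-k})^2 .$$
Then
$$\mathbb E(\langle w,f\rangle-\bar f)^2=\frac{(1-2\eta)^2}k\sum_l\hat w_l^2+\eta^2N(w).\tag{3}$$

Suppose that $\eta^2N(w)\le4/k$, and put $\delta=2k^{-3/8}$. Then $\sum_xw_x\ge1-\delta$, and $|w_x|\le2\delta$ for every $x$. For large $k$ this has two consequences:

* **(i)** $w$ has at least two nonzero entries.
* **(ii)** If $\operatorname{supp}w\subseteq S_\omega$ with $\omega=(j,\dots)$, then $\hat w_j\ge1-\delta-4m\delta=1-o(1)$.

So for every $w$ supported on some $S_\omega$, either the last term of (3) exceeds $4/k$ or (ii) applies. In both cases (3) is at least $(1-o(1))/k$. Together with Step 1, this proves part 1.

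### Step 3: the network

Let $\mathbb F$ have order $P$, a power of 2 that is very large in terms of $k$. Partition $\mathbb F$ into equal sets $L_x$, $x\in X$. Choose disjoint sets $\Gamma_\omega\subseteq\mathbb F$, $\omega\in\Omega_0$, each of size $\lfloor P/|\Omega_0|\rfloor$.

The units are the points of $\mathbb F^3$. A unit has *type* $x$ if its first coordinate lies in $L_x$. For $t\in\Gamma_\omega$, each line with direction $(1,t,t^2)$ carries one *block*, consisting of its points with type in $S_\omega$. Two distinct units are adjacent in $G$ unless they share a block.

By the Vandermonde determinant, any three distinct directions $(1,t,t^2)$ are linearly independent, so these lines form no triangle. Hence:

* **(iii)** If two distinct units lie in a block $B$, then any third unit adjacent to neither also lies in $B$.

*Linear lower bound.* Draw $f_1$ and $f_0$ from (2), with the same $J$ and independent signs. For a unit $i$ of type $x$, set $y_{i,1}=f_1(x)$ and $y_{i,0}=-f_0(x)$. Then $\tau=\bar f_1+\bar f_0$.

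Fix any assignment $z$. A linear estimator takes the form $\langle w^1,f_1\rangle+\langle w^0,f_0\rangle$, where $w^e$ is supported on the types of the units that reveal $y_{i,e}$. Its Bayes risk is
$$\frac{(1-2\eta)^2}k\sum_l(\hat w^1_l+\hat w^0_l)^2+\eta^2N(w^1)+\eta^2N(w^0).$$

Suppose this is at most $4/k$. By (i), two distinct units reveal their treated outcomes. They are treated and non-adjacent, so they share a block. Any other unit that reveals an outcome has no treated neighbour, so by (iii) it lies in the same block. Thus $w^1$ and $w^0$ are supported on the same $S_\omega$, and by (ii) the Bayes risk is at least $(4-o(1))/k$.

This holds for every $z$, so $R_{\rm lin}\ge(4-o(1))/k$.

*Nonlinear upper bound.* For any $y\in K_\infty$, let $f(x)$ be the mean of $(y_{i,1}-y_{i,0})/2$ over the units of type $x$. Then $|f|\le1$ and $\tau=2\bar f$.

Draw $\omega$, then $t\in\Gamma_\omega$, then a line with direction $(1,t,t^2)$, all uniformly. Treat each unit of its block $B$ independently with probability $1/2$, and treat no one else. Since $B$ is independent in $G$, each $i\in B$ reveals $y_{i,z_i}$.

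For $x\in S_\omega$, let $\tilde f(x)$ be the mean of $(2z_i-1)y_{i,z_i}$ over the units of $B$ with type $x$. Apply Lemma 5 with $L=L_x$ and $\lambda$ the identity, conditioning on $t\in\Gamma_\omega$:
$$\mathbb E\big[(\tilde f(x)-f(x))^2\mid\omega\big]\le\frac{2P}{|L_x||\Gamma_\omega|}=\frac{2^{k+1}}{|\Gamma_\omega|}.$$
For fixed $k$ this tends to 0 as $P\to\infty$, uniformly in $y$.

The estimator $\hat\mu$ of Step 1 is 1-Lipschitz in the maximum norm of its at most $2^k$ inputs. Apply it to $\tilde f$ and double the result. For $P$ large enough, this gives $R\le(8/\pi+o(1))/k$, which proves part 2. ∎

## 6. Proof of Theorem 3

We reduce from the following gap problem, due to Zuckerman [14], who derandomised a reduction of Feige and Kilian [5]. For every $\kappa\in(0,1/2)$, it is NP-hard to distinguish $m$-vertex graphs $F$ with chromatic number $\chi(F)\le m^\kappa$ from those with $\chi(F)\ge m^{1-\kappa}$.

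Fix a rational $\kappa\in(0,\varepsilon/3]$ and assume that $m$ is large. Implied constants may depend on $\kappa$.

Let $P$ and $b$ be the least powers of 2 with $P\ge m$ and $b\ge m^\kappa$. Let $\mathbb F$ be the field of order $P$, and identify $V(F)$ with a set $L\subseteq\mathbb F$. Fix an additive surjection $\lambda:\mathbb F\to A$ with $|A|=b$.

**A family of lines.** Put $r=\lceil4/\kappa\rceil+1$. Given a family $\mathcal L$ of non-vertical lines in $\mathbb F^2$, call a set of $r$ points *bad* if no three are collinear and all $\binom r2$ connecting lines belong to $\mathcal L$. We construct $\mathcal L$ with no bad set and
$$|\mathcal L|\ge P^{2-\kappa}/4 .$$

Let $\delta$ be the power of 2 in $(P^{-\kappa}/2,P^{-\kappa}]$. Include each of the $P^2$ non-vertical lines independently with probability $\delta$. The number $Z$ of bad sets satisfies
$$\mathbb EZ\le P^{2r}\delta^{\binom r2}\le1,$$
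so $\mathbb E(|\mathcal L|-Z)\ge\delta P^2-1$.

The quantity $|\mathcal L|-Z$ is a polynomial in the inclusion indicators with $P^{O(r)}$ monomials. The method of conditional expectations therefore finds, in deterministic polynomial time, a family with $|\mathcal L|-Z\ge\delta P^2-1$. Deleting one line for each bad set gives the required family.

**The network.** The units are $L\times\mathbb F\times A$, so $n=\Theta(m^{2+\kappa})$. If $\ell$ is a line of slope $t$ through $(u,v)$, define the *$\ell$-colour* of the unit $(u,v,c)$ to be $c-\lambda(ut^2)$.

Distinct units $(u,v,c)$ and $(u',v',c')$ are **non-adjacent** exactly when all three of the following hold:

* $u\ne u'$;
* the line $\ell$ through $(u,v)$ and $(u',v')$ belongs to $\mathcal L$;
* $uu'\notin E(F)$, or the two units have different $\ell$-colours.

**Case $\chi(F)\le m^\kappa$.** Let $\mathrm{col}:L\to A$ be a proper colouring. Choose a line $v=\beta+ut$ uniformly from $\mathcal L$, and choose $\gamma\in A$ uniformly. The set
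$$I=\{(u,\ \beta+ut,\ \mathrm{col}(u)+\gamma+\lambda(ut^2)):u\in L\}$$
is independent in $G$, because its colours along that line are $\mathrm{col}(u)+\gamma$.

Treat each unit of $I$ independently with probability $1/2$, treat no one else, and estimate $\tau$ by
$$\frac2m\sum_{i\in I}(2z_i-1)y_{i,z_i}.$$
Apply Lemma 5 to the outcomes composed with the bijection $(u,v,c)\mapsto(u,v,c+\mathrm{col}(u))$, conditioning on the line belonging to $\mathcal L$. The risk is at most $32P^\kappa/m$ on $K_2\supseteq K_q$. Hence
$$R=O(m^{\kappa-1})=O(n^{-1/2+3\kappa/4}).$$

**Case $\chi(F)\ge m^{1-\kappa}$.** Remove independent sets of size greater than $2m^\kappa$ from $F$ for as long as possible. Fewer than $m^{1-\kappa}/2$ sets are removed. The remaining vertex set $U$ therefore satisfies
$$|U|\ge\chi(F[U])\ge m^{1-\kappa}/2,\qquad\alpha(F[U])\le2m^\kappa .$$
Put $W=U\times\mathbb F\times A$, so that $|W|/n\ge m^{-\kappa}/2$.

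Let $I\subseteq W$ be independent in $G$, with $|I|\ge2$. Its units project to distinct points of $\mathbb F^2$, and all their connecting lines belong to $\mathcal L$. A maximal subset of these points with no three collinear has fewer than $r$ elements. By maximality, its connecting lines cover all the points.

On each such line, the units of $I$ with a given colour have distinct first coordinates, and these form an independent set of $F[U]$. Hence
$$|I|\le\alpha_0:=\binom r2\cdot b\cdot2m^\kappa=O(m^{2\kappa}).$$

Now use Theorem 1. Take $\Sigma=\frac12(\mathrm{Id}+\mathbf 1\mathbf 1^\top)$ on the coordinates $W\times\{1\}$, and zero elsewhere. This matrix lies in $\mathcal C$ for every $q$.

Under any assignment, the units of $W$ that reveal $y_{i,1}$ form an independent set $I$. For weights $w$ on $I$, Cauchy–Schwarz gives
$$2(w-a)^\top\Sigma(w-a)\ge\Big(\frac{|W|}n-\sum_{i\in I}w_i\Big)^2+\sum_{i\in I}\Big(w_i-\frac1n\Big)^2\ge\frac{(|W|-\alpha_0)^2}{n^2(\alpha_0+1)} .$$
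Therefore
$$R\ge\tfrac2\pi\rho=\Omega(m^{-4\kappa})=\Omega(n^{-2\kappa}).$$

Since $\kappa\le\varepsilon/3$, the two cases give the stated gap for large $m$. ∎

## 7. Proof of Theorem 4

We round a semidefinite relaxation, using a weighted version of the Conflict Graph Design [9].

Change the signs of the $y_{i,0}$ and multiply the estimand by $n$, so that $a=\mathbf1$. For a diagonal matrix $D\succeq0$, let
$$h(D)=\max_{t\in T}\sum_vD_vt_v.$$
By Hölder's inequality, $h$ is an explicit sum of two norms. It satisfies $y^\top Dy\le h(D)$ on $K_q$, and $h(\mathrm{Id})=2n$.

**The relaxation.** Let $\vartheta$ be the infimum of $h(D)$ over diagonal $D\succeq\mathrm{Id}$, vectors $\mu$ and symmetric matrices $W$ such that
$$W\succeq\mu\mu^\top,\qquad W_{uv}=0\ \text{ for }uv\in E(H),\qquad W-\mu\mathbf1^\top-\mathbf1\mu^\top+\mathbf1\mathbf1^\top\preceq D .$$
These are semidefinite constraints with a convex objective. The ellipsoid method finds a feasible point with $h(D)\le2\vartheta$ in polynomial time.

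We claim that $\vartheta\le3\rho$. For $M\succeq0$, semidefinite duality followed by Sion's theorem gives
$$\max_{\Sigma\in\mathcal C}\operatorname{tr}(M\Sigma)=\max_{t\in T}\inf_{D\succeq M}\sum_vD_vt_v=\inf_{D\succeq M}h(D),$$
where $D$ ranges over diagonal matrices. So by (1), $\rho$ is the infimum of $h(D)$ over all $p$, $w$ and $D\succeq M(p,w)$.

For any such triple, $(D+\mathrm{Id},\ \mathbb Ew_z,\ \mathbb Ew_zw_z^\top)$ is feasible for the relaxation. Hence $\vartheta\le\rho+2n$. Every assignment leaves at least $n$ coordinates unobserved, so $\Sigma=\mathrm{Id}$ shows that $\rho\ge n$. This proves the claim.

It remains to turn a feasible point into a procedure with risk $O(\sqrt d)\,h(D)$.

**Discarding coordinates.** Put $C=W-\mu\mu^\top$. Then
$$C\succeq0,\qquad C+(\mathbf1-\mu)(\mathbf1-\mu)^\top\preceq D.$$
Since $D$ is diagonal, changing the signs of the $y_v$ shows that $\big(\sum_v|1-\mu_v||y_v|\big)^2\le y^\top Dy$. So omitting the coordinates in $U=\{v:\mu_v<1/2\}$ causes squared bias at most $4y^\top Dy$.

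**A spectral bound.** From now on restrict all matrices to $H-U$, and let $A$ be its adjacency matrix.

The matrix $D^{-1/2}CD^{-1/2}$ has operator norm at most 1, and $|C_{uv}|=\mu_u\mu_v\ge1/4$ on edges. Hence every column of $B=D^{-1/2}AD^{-1/2}$ has Euclidean norm at most 4.

Orient the edges with out-degrees at most $d$, and split $B=B_0+B_0^\top$ accordingly. Cauchy–Schwarz in each row gives $\|B_0x\|^2\le16d\|x\|^2$, so $\|B\|\le8\sqrt d$. Set $p_v=1/(32\sqrt d\,D_v)$ and $Q=\operatorname{diag}(p_v)$. Then
$$\|Q^{1/2}AQ^{1/2}\|\le1/4.\tag{4}$$

For any nonempty vertex set $X$, test (4) on the vector $(\sqrt{p_v}\,1_{v\in X})_v$. This shows that some $v\in X$ has $\sum_{u\in X,\,u\sim v}p_u\le1/4$. Placing such a vertex last and recursing gives an order in which the set $E_v$ of earlier neighbours of each $v$ satisfies
$$\sum_{u\in E_v}p_u\le1/4 .$$

**The procedure.** Draw independent $\xi_v\sim\mathrm{Bernoulli}(p_v)$ and set
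$$w_v=\frac{\xi_v}{p_v}\prod_{u\in E_v}\frac{1-\xi_u}{1-p_u}.$$
The support of $w$ is independent in $H$. Choose an assignment that reveals it, and output $\sum_vw_vy_v$.

We have $\mathbb Ew_v=1$ and $\mathbb Ew_v^2\le4/(3p_v)$. For adjacent $u,v$, $\operatorname{Cov}(w_u,w_v)=-1$. For distinct non-adjacent $u,v$,
$$0\le\operatorname{Cov}(w_u,w_v)=\prod_{x\in E_u\cap E_v}(1-p_x)^{-1}-1\le\tfrac43(AQA)_{uv}.$$
So $|\operatorname{Cov}(w)|\le\frac43(Q^{-1}+A+AQA)$ entrywise. By (4),
$$\|Q^{1/2}\operatorname{Cov}(w)Q^{1/2}\|\le\tfrac43\big(1+\tfrac14+\tfrac1{16}\big)<2 .$$

The variance is thus at most $64\sqrt d\,y^\top Dy$. Adding the squared bias, the worst-case risk is at most $68\sqrt d\,h(D)$. By Theorem 1, $h(D)\le6\rho\le3\pi R$. Therefore
$$\frac{h(D)}{3\pi}\le R\le68\sqrt d\;h(D),$$
and the procedure has worst-case risk $O(\sqrt d)\,R$. ∎

## 8. Remaining questions

We proved that $\pi/2$ is sharp for bounded outcomes, and the best constant for a fixed finite $q$ may be smaller. Theorem 3 concerns the direct effect, and hence contrastive effects in general. It does not determine the complexity of the problem restricted to the global effect.
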